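# REPRODUCING FREQUENCIES WITH A MARKOV CHAIN: BLANKET TIMES, COVER TIMES AND LOCAL TIMES WITHOUT REVERSIBILITY

Claude

*Autonomous unpublished manuscript*

Given an arbitrary irreducible Markov chain on a finite set, we determine how long it must run before the empirical frequencies of all states are simultaneously close to their limits. The answer is expressed by a Gaussian field, with constants that depend neither on the chain nor on the number of states. This extends the blanket time theorem of Ding, Lee and Peres to nonreversible chains.

We show that their cover time theorem extends as well, unless the chain contains a long directed cycle. We also prove that the Gaussian condition for the continuity of the local times of a recurrent Markov process is necessary without any symmetry assumption.

## 1. Introduction.

Rosenberg, Solan and Vieille (2004) looked for a simple process whose typical realization has the statistics of a given finite sequence. The obvious candidate is the homogeneous Markov chain built from the observed transitions. They noted that it succeeds if it mixes well enough and may fail otherwise, and they got around the difficulty by cutting the process into pieces. Their measure of mixing is the largest expected hitting time, and their frequency estimate (their Theorem 3) treats one state at a time.

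We take up the underlying question. How long must a Markov chain run before *all* states have been visited in the right proportions? A chain built from observed transitions has no reason to be reversible, so the answer must cover every chain.

For reversible chains the answer is known. Winkler and Zuckerman (1996) called this time the *blanket time*. They conjectured that it is comparable to the *cover time*, the time needed to visit every state. After partial results by Kahn, Kim, Lovász and Vu (2000), the conjecture was proved by Ding, Lee and Peres (2012). Both times are of order $\Gamma^2$, where $\Gamma$ is Talagrand's functional $\gamma_2$ for the square root of the commute time. Zhai (2018) gave sharp asymptotics for the cover time. The lower bounds rest on an isomorphism between local times and the Gaussian free field, which requires reversibility.

The same obstacle appears for general Markov processes. Continuity of local times is characterized for Lévy processes [Barlow (1988)] and for symmetric processes [Marcus and Rosen (1992)]. For nonsymmetric recurrent processes, Eisenbaum and Kaspi (2007) proved that continuity of an associated Gaussian process is sufficient, and recorded the search for a necessary and sufficient condition as open. Marcus and Rosen (2017) obtained partial converses for the related permanental processes.

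We prove the following, with no reversibility assumption.

(i) Once the length of the run is large compared to $\Gamma^2$, the largest relative error in the frequencies is approximately the maximum of a Gaussian field, uniformly over all chains.

(ii) In continuous time, the blanket time of every chain is of order $\Gamma^2$.

(iii) The cover time is also of order $\Gamma^2$, unless the chain, watched on some set of states, is nearly a long deterministic cycle.

(iv) The condition of Eisenbaum and Kaspi is necessary.

To our knowledge these statements are new for nonreversible chains. We do not determine the cover time of chains that contain long cycles.

Section 2 deals with long runs and proves (i), by comparing the chain with a linear function of independent Poisson processes. Section 3 deals with runs of any length and proves (ii)–(iv), by exploiting the independence of holding times at each scale.

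## 2. The basic problem.

Throughout, $S$ is a finite set with $|S|\ge2$, and $p$ is an irreducible transition function on $S$ with invariant probability $\mu$. The letters $c,C$ denote positive absolute constants that may change from line to line, and subscripts indicate any dependence. We write $\asymp$ for equality up to absolute factors, and $\|\cdot\|$ for the supremum norm. Unless it is specified, the initial state is arbitrary.

### 2.1. Presentation.

Let $(Y_n)$ be the chain with transition function $p$, and let $\nu_n$ be the empirical distribution of $Y_0,\dots,Y_{n-1}$. Let $(X_t)$ make the same steps at the jump times of a rate one Poisson process. Up to the unit of time, every irreducible continuous-time chain on $S$ has this form. The *local time* at $y$ is

$$L_y(t)=\frac1{\mu(y)}\int_0^t 1_{\{X_s=y\}}\,ds .$$

Note that $\sum_y\mu(y)L_y(t)=t$.

Let $T_y$ be the hitting time of $y$. Set $h(x,y)=\mathbf E_xT_y$, and let $\kappa(x,y)=h(x,y)+h(y,x)$ be the commute time. Distances in $S$ always refer to the metric $\sqrt\kappa$, whose diameter is denoted by $\Delta$.

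**Definition 1.** For a finite metric space $(I,d)$,

$$\gamma_2(I,d)=\min\ \max_{i\in I}\sum_{j\ge0}2^{j/2}\operatorname{diam}A_j(i).$$

The minimum is over increasing sequences of partitions $(\mathcal A_j)$ with $\mathcal A_0=\{I\}$ and $|\mathcal A_j|\le2^{2^j}$, and $A_j(i)$ is the cell of $\mathcal A_j$ that contains $i$. We set $\Gamma=\gamma_2(S,\sqrt\kappa)$.

One has $1\le\Delta\le\Gamma\le C\Delta\sqrt{\log|S|}$. The majorizing measure theorem [Talagrand (2014), Theorem 2.4.1] states that a centered Gaussian family $(g_i)$ satisfies $\mathbf E\max_i g_i\asymp\gamma_2(I,d)$, where $d(i,i')^2=\mathbf E(g_i-g_{i'})^2$.

An *edge* is a pair $e=(a,a')$ with $p(a,a')>0$. We set

$$q_e=\mu(a)p(a,a'),\qquad v_y(e)=h(a,y)-h(a',y),\qquad \bar v_y(e)=v_y(e)-1+\frac{1_{\{a=y\}}}{\mu(y)}.$$

With independent standard normal variables $\xi_e$, define

$$G_y=\sum_e\sqrt{q_e}\,v_y(e)\,\xi_e,\qquad \bar G_y=\sum_e\sqrt{q_e}\,\bar v_y(e)\,\xi_e .$$

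Lemma 1 below shows that $\mathbf E(G_x-G_y)^2=2\kappa(x,y)$ and $\sum_y\mu(y)G_y=0$. Hence $\mathbf E\|G\|\asymp\mathbf E\max G\asymp\Gamma$. Finally, $W$ denotes the Wasserstein distance of order one between the laws of two real variables.

**Theorem 1.** *For every irreducible $p$, the following hold.*

(A1) *For all $t>0$ and $n\ge1$,*

$$\mathbf E\Big\|\frac{L(t)}t-1\Big\|\le C\Big(\frac\Gamma{\sqrt t}+\frac{\Gamma^2}t\Big),\qquad \mathbf E\Big\|\frac{\nu_n}\mu-1\Big\|\le C\Big(\frac\Gamma{\sqrt n}+\frac{\Gamma^2}n\Big).$$

(A2) *For all $t,n\ge\Gamma^2$,*

$$W\Big(\Big\|\frac{L(t)}t-1\Big\|,\frac{\|G\|}{\sqrt t}\Big)\le C\Big(\frac{\Gamma^2}t\Big)^{2/3},\qquad W\Big(\Big\|\frac{\nu_n}\mu-1\Big\|,\frac{\|\bar G\|}{\sqrt n}\Big)\le C\Big(\frac{\Gamma^2}n\Big)^{2/3}.$$

*The same bounds hold with the maximal coordinate in place of the norm.*

The error in (A2) is of smaller order than $\Gamma/\sqrt t$, and it does not involve $|S|$. Thus, in continuous time, the mean error equals $\varepsilon$ at time $(1+O(\varepsilon^{1/3}))(\mathbf E\|G\|)^2/\varepsilon^2$, uniformly over all chains.

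We now return to the question of Rosenberg, Solan and Vieille. Let $\mathbf x=(x_0,\dots,x_N)$ visit every state, with $x_N=x_0$. Its observed transition function $p^{\mathbf x}$ is irreducible, and the invariant probability of $p^{\mathbf x}$ is the observed frequency $\nu^{\mathbf x}$.

**Corollary 1.** *Let $p=p^{\mathbf x}$ and $\mathrm{Err}=\max_s\mathbf E_s\|\nu_N/\nu^{\mathbf x}-1\|$. Then $\mathrm{Err}\le C(\Gamma/\sqrt N+\Gamma^2/N)$. If $p(a,a)\ge1/2$ for every $a$, then also $\mathrm{Err}\ge c\min\{1,\Gamma/\sqrt N\}$.*

For such sequences, the homogeneous chain reproduces all frequencies precisely when $\Gamma^2/N$ is small.

### 2.2. A linear representation.

**Lemma 1.** *Let $f$ be $v$ or $\bar v$. Then $\sum_y\mu(y)f_y=0$, and*

$$\max_e|f_x(e)-f_y(e)|\le\kappa(x,y),\qquad \sum_eq_e(f_x(e)-f_y(e))^2\le2\kappa(x,y).$$

*The last sum equals $2\kappa(x,y)$ for $f=v$. It is at least $\kappa(x,y)$ for $f=\bar v$ if $p(a,a)\ge1/2$ for every $a$.*

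**Proof.** The one-step equations and the mean return time formula give

$$(\mathrm{Id}-p)h(\cdot,y)=1-1_y/\mu(y).\tag{1}$$

Hence $\sum_y\mu(y)h(\cdot,y)$ is harmonic, and therefore constant. This gives the first assertion.

Let $u=h(\cdot,y)-h(\cdot,x)$. By the triangle inequality for $h$, we have $u(y)\le u\le u(x)$, and $u(x)-u(y)=\kappa(x,y)$. Moreover,

$$(v_y-v_x)(e)=u(a)-u(a'),\qquad(\bar v_y-\bar v_x)(e)=pu(a)-u(a').$$

The bound on the maximum follows. By (1),

$$\sum_eq_e(u(a)-u(a'))^2=2\langle u,(\mathrm{Id}-p)u\rangle_\mu=2\kappa(x,y).$$

Passing from $v$ to $\bar v$ replaces, for each $a$, the second moment of $u(a)-u(a')$ by its variance. If $a'=a$ with probability at least $1/2$, the variance is at least half the second moment, by the Cauchy–Schwarz inequality. □

The Euclidean nature of $\sqrt\kappa$ for general chains is known [Doyle and Steiner (2011)]. What matters here is that individual increments are bounded by the *square* of the distance.

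We construct $X$ from independent Poisson processes $\Pi_e$ with rates $q_e$. While $X$ is at $a$, it takes the step $e=(a,a')$ when $L_a$ reaches a point of $\Pi_e$. For $\lambda\in[0,\infty)^S$, set

$$Z^f_y(\lambda)=\sum_{e=(a,a')}\big(\Pi_e(\lambda_a)-q_e\lambda_a\big)f_y(e).$$

We write $Z^f(t)$ when all the $\lambda_a$ equal $t$. Let $\sigma_n$ be the time of the $n$th step. Summing along the path and using (1), we obtain

$$\begin{aligned}Z^v_y(L(t))&=L_y(t)-t+h(X_0,y)-h(X_t,y),\\ Z^{\bar v}_y(L(\sigma_n))&=n\big(\nu_n(y)/\mu(y)-1\big)+h(Y_0,y)-h(Y_n,y).\end{aligned}\tag{2}$$

In both lines, the difference of hitting times is at most $\Delta^2$ in absolute value.

### 2.3. A smooth maximum.

In this section $(I,d)$ is a finite metric space with at least two points, and $\gamma=\gamma_2(I,d)$. We are given functions $(f_i)_{i\in I}$ on the edges, whose convex hull contains $0$, such that

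$$\max_e|f_i(e)-f_{i'}(e)|\le d(i,i')^2,\qquad\sum_eq_e(f_i(e)-f_{i'}(e))^2\le2d(i,i')^2.\tag{3}$$

We denote by $\partial_e$ the derivative on $\mathbb R^I$ in the direction $f(e)=(f_i(e))_i$.

Comparing maxima through the log-sum-exp function is standard [Chatterjee (2005), Chernozhukov, Chetverikov and Kato (2013)], but it costs powers of $\log|I|$. We avoid this cost by nesting that function along the partitions of Definition 1. A related multilevel construction appears in Asadi and Abbe (2020).

**Lemma 2.** *For every $\theta>0$ there is a smooth function $F$ on $\mathbb R^I$, whose gradient is a probability vector, such that:*

(F1) $0\le F(z)-\max z\le2\gamma/\theta$.

(F2) $0\le\partial_e^2F\le\theta\gamma^3$ *and* $\sum_eq_e\partial_e^2F\le2\theta\gamma$.

(F3) $|\partial_e^3F|\le3\theta\gamma\,\partial_e^2F$.

**Proof.** Take an optimal sequence of partitions. Its cells are eventually singletons, and for $A=\{i\}$ we set $F_A(z)=z_i$. For any other $A\in\mathcal A_j$, set

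$$r_A=(\operatorname{diam}A)^2,\qquad\beta_A=\frac{\theta2^{j/2}}{\operatorname{diam}A},\qquad F_A=\frac1{\beta_A}\log\sum_B\exp(\beta_AF_B),$$

where $B$ ranges over the cells of $\mathcal A_{j+1}$ inside $A$. Let $F=F_I$. The excess of $F_A$ over $\max_BF_B$ is at most $2^{j/2+1}\operatorname{diam}A/\theta$, which gives (F1).

Put $\pi_B=\exp(\beta_A(F_B-F_A))$ and $\delta_B(e)=\partial_eF_B-\partial_eF_A$. Differentiation gives $\nabla F_A=\sum_B\pi_B\nabla F_B$ and

$$\partial_e^2F_A=\sum_B\pi_B\big(\partial_e^2F_B+\beta_A\delta_B(e)^2\big),$$

$$\partial_e^3F_A=\sum_B\pi_B\big(\partial_e^3F_B+3\beta_A\delta_B(e)\,\partial_e^2F_B+\beta_A^2\delta_B(e)^3\big).$$

The function $\delta_B$ is a difference of two convex combinations of the $f_i$, $i\in A$. By (3), $|\delta_B(e)|\le r_A$ and $\sum_eq_e\delta_B(e)^2\le2r_A$.

Set $\varepsilon_A=0$ for singletons, and $\varepsilon_A=\beta_Ar_A+\max_B\varepsilon_B$ otherwise. Induction from the singletons yields

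$$0\le\partial_e^2F_A\le\varepsilon_Ar_A,\qquad\sum_eq_e\partial_e^2F_A\le2\varepsilon_A,\qquad|\partial_e^3F_A|\le3\varepsilon_A\partial_e^2F_A.$$

Since $\varepsilon_I\le\theta\gamma$ and $r_I\le\gamma^2$, the lemma follows. □

Let $Z=Z^f$ and $G^f=\sum_e\sqrt{q_e}f(e)\xi_e$. Both have nonnegative maxima, since $0$ is in the convex hull of the $f_i$.

**Lemma 3.** (i) *If $\rho$ is an integrable stopping time for the processes $\Pi_e$, then $\mathbf E\max Z(\rho)\le C(\gamma\sqrt{\mathbf E\rho}+\gamma^2)$. If $\lambda\in[0,t]^S$, then $\mathbf E\max Z(\lambda)\le C(\gamma\sqrt t+\gamma^2)$.*

(ii) *For every $t>0$, $W(\max Z(t),\sqrt t\max G^f)\le C(\gamma^{4/3}t^{1/3}+\gamma^2)$.*

**Proof.** Let $\theta\le1/\gamma$ and $\varepsilon=\theta\gamma$. By (F3) and Gronwall's lemma,

$$\partial_e^2F(z+sf(e))\le21\,\partial_e^2F(z)\qquad\text{for }0\le s\le1.\tag{4}$$

The generator of $Z$, applied to $F$, is $\sum_eq_e[F(z+f(e))-F(z)-\partial_eF(z)]$. By (4) and (F2), it is at most $21\varepsilon$. Optional stopping and Fatou's lemma give

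$$\mathbf E\max Z(\rho)\le2\gamma/\theta+21\theta\gamma\,\mathbf E\rho.$$

Take $1/\theta=\max\{\gamma,\sqrt{\mathbf E\rho}\}$. The bound for $\lambda$ follows from Jensen's inequality, because $Z(t)-Z(\lambda)$ is centered and independent of $Z(\lambda)$.

We turn to (ii). By (i) we may assume that $t\ge\gamma^2$. Let $\omega=\gamma/\theta$. Every $1$-Lipschitz function is within $\omega$ of a function $\varphi$ with $|\varphi^{(k)}|\le C\omega^{1-k}$ for $k=1,2,3$. Set $\Psi=\varphi\circ F$, so that

$$|\partial_e^3\Psi|\le C\big(\omega^{-2}|\partial_eF|^3+\omega^{-1}|\partial_eF|\,\partial_e^2F+|\partial_e^3F|\big).$$

By (3), $|\partial_eF|\le\gamma^2$ and $\sum_eq_e(\partial_eF)^2\le2\gamma^2$. By (4), $\partial_eF$ varies by at most $21\partial_e^2F(z)$ on the segment from $z$ to $z+f(e)$. Together with (F2), (F3) and (4), this gives

$$\sum_eq_e\sup_{0\le s\le1}|\partial_e^3\Psi(z+sf(e))|\le C\Big(\frac{\gamma^4}{\omega^2}+\frac{\gamma^2\varepsilon}\omega+\varepsilon^2\Big)\le C\varepsilon^2.$$

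Take $G^f$ independent of $Z$. The derivative of $s\mapsto\mathbf E\Psi(Z(s)+\sqrt{t-s}\,G^f)$ is the expectation, at the current point, of

$$\sum_eq_e\big[\Psi(\cdot+f(e))-\Psi-\partial_e\Psi-\tfrac12\partial_e^2\Psi\big].$$

It is therefore at most $C\varepsilon^2$ in absolute value. By (F1), the distance in (ii) is at most $C(\gamma/\theta+t\theta^2\gamma^2)$. Take $\theta=(t\gamma)^{-1/3}$. □

### 2.4. Proof of Theorem 1.

Let $f$ be $v$ or $\bar v$. By Lemma 1, Section 2.3 applies to $I=S$. It also applies to the family $(\pm f_y)$ on two copies of $S$ placed at distance $2\Delta$, for which $\gamma\le C\Gamma$. Thus Lemma 3 holds for norms as well as for maxima.

Let $\sigma=t$, or let $t$ be an integer and $\sigma=\sigma_t$. In both cases $\mathbf E|\sigma-t|\le\sqrt t$. Put

$$M=\mathbf E\|L(\sigma)-t\|<\infty,\qquad\lambda^*=\max\{t,\max_aL_a(\sigma)\}.$$

We compare both $Z^f(L(\sigma))$ and $Z^f(t)$ with $Z^f(\lambda^*)$.

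Given the path up to $\sigma$, the unused parts of the processes $\Pi_e$ are independent Poisson processes. This is the strong Markov property at the multiparameter stopping time $L(\sigma)$ [Ethier and Kurtz (1986), Chapter 6]. Apply the second part of Lemma 3(i) conditionally, with $\lambda_a=\lambda^*-L_a(\sigma)$. It gives

$$\mathbf E\|Z^f(\lambda^*)-Z^f(L(\sigma))\|\le C(\Gamma\sqrt M+\Gamma^2).$$

Next, $\lambda^*$ is an ordinary stopping time for the $\Pi_e$. Indeed, their restrictions to $[0,s]$ decide whether some local time exceeds $s$ by time $\sigma$. Since $\lambda^*\ge t$ and $\mathbf E(\lambda^*-t)\le M$, the first part of Lemma 3(i) gives the same bound for $Z^f(\lambda^*)-Z^f(t)$. Hence

$$\mathbf E\|Z^f(L(\sigma))-Z^f(t)\|\le C(\Gamma\sqrt M+\Gamma^2).\tag{5}$$

Take $f=v$. By (2), (5) and Lemma 3(i), we have $M\le C(\Gamma\sqrt t+\Gamma^2+\Gamma\sqrt M)$, so that $M\le C(\Gamma\sqrt t+\Gamma^2)$. The right-hand side of (5) is thus at most $C(\Gamma^{3/2}t^{1/4}+\Gamma^2)$.

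Now (A1) follows from (2) and Lemma 3(i). For $t\ge\Gamma^2$ the last bound is at most $C\Gamma^{4/3}t^{1/3}$, and (A2) follows from (2) and Lemma 3(ii). □

**Proof of Corollary 1.** The upper bound is (A1). If $p(a,a)\ge1/2$ for every $a$, Lemma 1 gives $\mathbf E\|\bar G\|\ge c\Gamma$. By (A2), the error after $n$ steps is then at least $c\Gamma/\sqrt n$ for $n\ge C_1\Gamma^2$, with $C_1$ absolute. By the Markov property, the worst-case error after $kN$ steps is at most that after $N$ steps. If $N<C_1\Gamma^2$, choose $k$ with $C_1\Gamma^2\le kN\le2C_1\Gamma^2$. □

## 3. The general problem.

### 3.1. Presentation and discussion.

We now allow runs shorter than $\Gamma^2$, for which the errors are no longer small. For $\delta\in(0,1)$, the weak and strong blanket times are

$$B_\delta=\inf\{t>0:\min_yL_y(t)\ge\delta t\},\qquad B^*_\delta=\inf\{t>0:\min_yL_y(t)\ge\delta\max_yL_y(t)\}.$$

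**Theorem 2.** *For every irreducible $p$, the following hold.*

(B1) *For every $\delta\in(0,1)$,*

$$c_\delta\Gamma^2\le\max_x\mathbf E_xB_\delta\le\max_x\mathbf E_xB^*_\delta\le C\Gamma^2/(1-\delta)^2 .$$

(B2) *For $t\ge C\Delta^2$, one has $\mathbf E\max_yL_y(t)-t\asymp\Gamma\sqrt t+\Gamma^2$.*

Ding, Lee and Peres (2012) approximate $\gamma_2$ of any finite metric space within a constant factor in deterministic polynomial time. The same is therefore possible for the blanket time of any chain.

Let $t_{\rm cov}=\max_x\mathbf E_x\max_yT_y$. It is the same in discrete and in continuous time, and $t_{\rm cov}\le C\Gamma^2$ by (B1). The reverse inequality can fail.

**Example** (A directed cycle). Let $p$ move deterministically around a cycle of length $N$. All commute times equal $N$, so that $\Gamma^2\asymp N\log N$, whereas $t_{\rm cov}=N-1$. Symmetrizing the chain gives the wrong answer for both times, namely order $N^2$. Here $\bar G=0$, which shows that the lower bound in Corollary 1 needs some hypothesis.

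This example turns out to be the only obstruction.

**Definition 2.** Let $j\ge3$ and $\varepsilon>0$. Distinct states $s_1,\dots,s_j$ form a *$(j,\varepsilon)$-cycle* if, starting from any $s_i$, the first other state of the list to be visited is $s_{i+1}$ with probability at least $1-\varepsilon$. Indices are taken modulo $j$.

**Theorem 3.** (C1) *If $p$ has no $(j,\varepsilon)$-cycle, then $c_{j,\varepsilon}\Gamma^2\le t_{\rm cov}\le C\Gamma^2$.*

(C2) *If $p$ has a $(j,1/(10j))$-cycle, consider the chain that records the successive distinct states visited in this cycle. For that chain, $\Gamma^2\ge c\,t_{\rm cov}\log j$.*

Thus, in a class of chains that is closed under such recording on subsets, the conjecture of Winkler and Zuckerman holds if and only if the class has no $(j,\varepsilon)$-cycle for some $j$ and $\varepsilon$. By Kolmogorov's criterion, a reversible chain has no $(3,1/3)$-cycle. In particular, (C1) gives a proof of the reversible cover time theorem that uses no isomorphism theorem.

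Our last result concerns a Borel right process and a compact metric set $\mathcal K$ of states. We assume that each point of $\mathcal K$ is regular for itself and is hit almost surely from every point of $\mathcal K$. Fix $o\in\mathcal K$. Normalize the local times $L_x$ so that, starting from $o$, the mean of $L_x$ at the time when $L_o$ reaches $1$ equals $1$. We also assume that $\kappa(x,y)=\mathbf E_xL_x(T_y)$ is continuous on $\mathcal K\times\mathcal K$.

Let $G$ be the centered Gaussian process with $G_o=0$ and $\mathbf E(G_x-G_y)^2=2\kappa(x,y)$. Its existence is checked in Section 3.5. Fix a countable dense set $\mathcal D\subseteq\mathcal K$, and set

$$\beta(x)=\lim_{\eta\downarrow0}\ \mathbf E\sup\{G_y-G_x:y\in\mathcal D,\ \operatorname{dist}(x,y)<\eta\}\in[0,\infty].$$

**Theorem 4.** *Let $x\in\mathcal K$ satisfy $\beta(x)>0$. From every initial state in $\mathcal K$, almost surely,*

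$$\limsup_{y\to x,\ y\in\mathcal D}\sqrt{L_y(t)}\ge\sqrt{L_x(t)}+c\,\beta(x)\qquad\text{for all }t\text{ with }L_x(t)>0.$$

*Consequently, if the local times have a jointly continuous version on $\mathcal K\times[0,\infty)$, then $G$ has a continuous version. If they have a version that is bounded on $\mathcal K$ at each time, then $G$ has a bounded version.*

In the setting of Eisenbaum and Kaspi (2007), their theorem supplies the converse for continuity. The local times are therefore jointly continuous if and only if $G$ is continuous.

The three proofs share one plan. In a well-separated set, most states hold the chain for a long local time at each visit (Section 3.2). Independence of holding times then produces a state with an unusually large local time, and one with an unusually small local time (Section 3.3). These gains add up along a tree (Section 3.4). The use of trees follows Talagrand (2014) and Ding, Lee and Peres (2012). Conditioning to obtain independent gamma variables is close to an idea of Marcus and Rosen (2017).

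### 3.2. Chains watched on a subset.

If a stopping time $\sigma$ is integrable and $X_\sigma=X_0=x$, then $\mathbf E_xL_y(\sigma)$ does not depend on $y$ [Aldous and Fill (2002), Chapter 2]. Applied to a commute between $x$ and $y$, this gives

$$\kappa(x,y)=\mathbf E_xL_x(T_y)=\mathbf E_xL_z(T_y)+\mathbf E_yL_z(T_x)\qquad\text{for every }z.\tag{6}$$

For $A\subseteq S$, watch $X$ on $A$, using $\sum_{y\in A}L_y$ as the clock. The result is an irreducible chain on $A$. Its occupation times are the $L_y$, and the counting measure is invariant for it. We denote its jump rates by $q(y,z)$, and set $q(y)=\sum_{z\ne y}q(y,z)$. If $A=\{x,y\}$, both rates equal $1/\kappa(x,y)$.

**Lemma 4.** *If $A$ has $N\ge2$ points at mutual distances at least $b$, then $q(y)\le4/b^2$ for at least half of them.*

**Proof.** Let $\mathcal E(f)=\frac12\sum_{y\ne z}q(y,z)(f(y)-f(z))^2$. Let $f_1,\dots,f_{N-1}$ be an $\mathcal E$-orthonormal basis of the functions on $A$ modulo constants.

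For $y\ne z$, set $u(a)=\mathbf E_aL_y(T_z)$. The generator maps $u$ to $1_z-1_y$, so that $\mathcal E(u)=u(y)-u(z)=\kappa(y,z)$. By the Cauchy–Schwarz inequality,

$$\kappa(y,z)=\frac{(u(y)-u(z))^2}{\mathcal E(u)}\le\sum_i(f_i(y)-f_i(z))^2.$$

Multiplying by $q(y,z)$ and summing, we get $b^2\sum_yq(y)\le2(N-1)$. □

This proof combines Foster's (1949) identity with the known fact that symmetrization increases resistances [Gaudillière and Landim (2014)].

Set $\tau_x(\ell)=\inf\{t:L_x(t)>\ell\}$. The next estimate is of a standard type.

**Lemma 5.** *Let $U$ be a convex combination of variables $L_y(\tau_x(\rho^2))$, over states $y$ within distance $D$ of $x$. For $u\ge1$,*

$$\mathbf P\big(|\sqrt U-\rho|>3D\sqrt u\big)\le4e^{-u}.$$

**Proof.** Write $U=U_0+U_1$, where $U_0$ is accumulated before $T_x$. Let $y\neq x$ and $\kappa=\kappa(x,y)$. The part of $L_y$ accumulated before $T_x$ is dominated by an exponential variable with mean $\kappa$. The remaining part is the sum of a Poisson$(\rho^2/\kappa)$ number of such exponential variables. By Jensen's inequality,

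$$\mathbf Ee^{U_0/(2D^2)}\le2,\qquad\mathbf Ee^{\lambda U_1}\le\exp\frac{\rho^2\lambda}{1-D^2\lambda}\quad\text{for all }\lambda<D^{-2}.$$

Chernoff's bound gives $\mathbf P(U_0>2D^2u)\le2e^{-u}$ and $\mathbf P(|\sqrt{U_1}-\rho|>D\sqrt u)\le2e^{-u}$. □

### 3.3. A single scale.

**Lemma 6.** *For every $\delta\in(0,1)$ there is $\alpha=\alpha_\delta\in(0,1)$ with the following property. Let $A\ni x$ have $N$ points at mutual distances in $[b,D]$. Let $\rho>0$ and $u\ge1$, and assume that*

$$w:=\alpha b\sqrt{\log N}\ge3D\sqrt u.$$

*Set $R_y=\sqrt{L_y(\tau_x(\rho^2))}$. With probability at least $1-Ce^{-u}$:*

(i) $\max_AR_y>\rho+w$, *provided that* $\rho>3D\sqrt u$;

(ii) $\min_AR_y\le\max\{\rho-w,\ \delta(\rho+3D\sqrt u)\}$.

**Proof.** We first consider the square root $\zeta$ of a gamma variable with integer shape $n\ge1$ and rate one. Its density is $g(s)=2s^{2n-1}e^{-s^2}/(n-1)!$. One has $g(\sqrt n)\ge c$ and $|(\log g)'(\sqrt n)|\le1$. Moreover, $(\log g)''\ge-2-8/\delta^2$ on $[\delta\sqrt n/2,\infty)$. Integrating $g$ over intervals of length $\delta/2$, we find that for $z\ge0$,

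$$\min\Big\{\mathbf P(\zeta>\sqrt n+z),\ \mathbf P\big(\zeta<\max\{\sqrt n-z,\delta\sqrt n\}\big)\Big\}\ge c_\delta e^{-C_\delta z^2}.\tag{7}$$

In particular, $\zeta$ lies on each side of $\sqrt n$ with probability at least $c$.

Watch the chain on $A$. Condition on the sequence of visited states and on the holding times at $x$. This determines the number $n_y$ of visits to each $y\ne x$ before $\tau_x(\rho^2)$. The variables $q(y)R_y^2$ are then independent gamma variables with shapes $n_y$, equal to $0$ if $n_y=0$.

Let $m_y=\sqrt{n_y/q(y)}$. By the last remark and Lemma 5, $\mathbf P(|m_y-\rho|>3D\sqrt u)\le Ce^{-u}$. Note that $\log N\ge9u/\alpha^2$, so that $N$ is large when $\alpha$ is small. By Markov's inequality and Lemma 4, with probability at least $1-Ce^{-u}$ there are at least $N/4$ states $y\ne x$ such that

$$|m_y-\rho|\le3D\sqrt u\le w\qquad\text{and}\qquad q(y)\le4/b^2.$$

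For such a state, apply (7) with $z=2w\sqrt{q(y)}\le4\alpha\sqrt{\log N}$. If $\alpha$ is small enough, the event $R_y\le\max\{m_y-2w,\delta m_y\}$ has conditional probability at least $N^{-1/2}$. So does the event $R_y>m_y+2w$ when $n_y\ge1$, which holds under the proviso in (i).

These events imply (ii) and (i), respectively. By independence, each conclusion fails with conditional probability at most $\exp(-\sqrt N/4)\le e^{-u}$. □

Holding times can make a local time small, but not zero. To find an unvisited state we use the absence of cycles.

**Lemma 7.** *Assume that $p$ has no $(j,\varepsilon)$-cycle. For every $r\ge1$ there is $K'=K'(j,\varepsilon,r)$ with the following property. Let $A\ni x$ have $N$ points at mutual distances in $[b,5rb]$. Let $u\ge1$ and*

$$b\sqrt u\le\rho\le b\sqrt{\log N}/K'.$$

*With probability at least $1-e^{-u}$, some state of $A$ is unvisited at time $\tau_x(\rho^2)$.*

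**Proof.** For $y,z\in A\setminus\{x\}$, set

$$H(y,z)=\mathbf E_yL_x(T_z)=\mathbf P_y(T_x<T_z)\,\kappa(x,z).$$

The function $H$ satisfies the triangle inequality, and $H(y,z)+H(z,y)=\kappa(y,z)$ by (6). A journey from $y$ to $z'$ and then to $z$ consists of the journey to the first visit to $z$, followed by one commute if $T_z<T_{z'}$. Hence

$$\mathbf P_y(T_z<T_{z'})\,\kappa(z,z')=H(y,z')+H(z',z)-H(y,z).\tag{8}$$

*Step 1: a large set with no short journeys.* Let $\eta=\varepsilon/(3j)$. By Ramsey's theorem there is $J$ such that every coloring of the pairs of $J$ points with $\lceil25r^2/\eta\rceil$ colors has a monochromatic set of size $j$. Draw an arrow from $y$ to $z\ne y$ if $H(y,z)\le\eta b^2/J$.

Suppose that the arrows contain a path through $J$ distinct states. It has a subsequence $s_1,\dots,s_j$ whose commute times all lie in one interval $[\kappa_0,\kappa_0+\eta b^2]$. For $i<k$ we then have

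$$H(s_i,s_k)\le\eta b^2,\qquad|H(s_k,s_i)-\kappa_0|\le\eta b^2.$$

By (8), $\mathbf P_{s_i}(T_{s_k}<T_{s_{i+1}})\le3\eta$ for every $i$ and every $k\notin\{i,i+1\}$, with indices modulo $j$. These states form a $(j,\varepsilon)$-cycle, a contradiction.

By the Gallai–Roy theorem, a directed graph with no directed path on $J$ vertices has a proper coloring with fewer than $J$ colors. Hence there is $A'\subseteq A\setminus\{x\}$ with $|A'|\ge(N-1)/J$ that contains no arrow. For distinct $y,z\in A'$,

$$\mathbf P_y(T_x<T_z)\ge\eta_1:=\eta/(25r^2J).$$

*Step 2: the argument of Matthews (1988).* List $A'$ in a uniformly random order $z_1,z_2,\dots$, independently of the chain. Let $\sigma_i$ be the first time by which $z_1,\dots,z_i$ have all been visited. The events $\{\sigma_i>\sigma_{i-1}\}$, $i\ge2$, are independent with probabilities $1/i$. Let $V$ be the number of them that occur.

Condition on the order and on the path up to $\sigma_{i-1}$, and suppose that $z_i$ is still unvisited. With probability at least $\eta_1$, the chain hits $x$ before $z_i$. It then accumulates at $x$, before hitting $z_i$, an exponential local time with mean at least $b^2$. Thus $L_x$ increases by at least $b^2$ during $[\sigma_{i-1},\sigma_i]$, with conditional probability at least $\eta_1/e$.

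Let $V'$ count these increases. Successive conditioning gives $\mathbf E\exp(-V'+\eta_1V/5)\le1$. Combining this with Chernoff's bound for $V$, we obtain $\mathbf P(V'\le c'\log N)\le C'N^{-c'}$, where $c',C'$ depend only on $j,\varepsilon,r$.

The local time at $x$ when $A'$ is covered is at least $b^2V'$. Since $\log N\ge K'^2\rho^2/b^2\ge K'^2u$, the lemma follows for large $K'$. □

### 3.4. A structure theorem.

Fix integers $r\ge4$ and $k\ge1$, and write $N_m=2^{2^m}$.

**Definition 3.** An *$n$-tree* is a subset of $S$, with a root and a value, built by the following rules.

- A single state is an $n$-tree of value $0$.
- Let $m\ge n$ and $b>0$. Take $N_m$ $(m+k)$-trees, each of diameter at most $4b/r$, whose roots are at mutual distances in $[b,5rb]$. Their union is an $n$-tree. Its root is that of the first subtree, and its value is $b2^{m/2}$ plus the smallest value of a subtree.

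**Lemma 8.** *For every $n$, there is an $n$-tree of value at least $c\Gamma/(rk)-C2^{n/2}\Delta$.*

**Proof.** We use Talagrand's partitioning theorem [Talagrand (2014), Theorem 2.3.16], which reads as follows. Call nonempty sets $H_l$ *$(a,r)$-separated* if $H_l$ lies in the ball of radius $a/r$ around a point $t_l$, where the $t_l$ are at mutual distances at least $a$ and lie in one ball of radius $ar$. Let $F_n$ be nonnegative set functions, nondecreasing for inclusion and nonincreasing in $n$. Assume that for all $n\ge0$ and $a>0$, any $N_{n+1}$ sets that are $(a,r)$-separated satisfy

$$F_n\Big(\bigcup_lH_l\Big)\ge\tfrac12a2^{n/2}+\min_lF_{n+1}(H_l).\tag{9}$$

Then $\Gamma\le Cr(F_0(S)+\Delta)$.

Let $V_n(H)$ be the supremum of the values of the $n$-trees contained in $H$. For sets as above, Definition 3 with $b=a/2$ and $m=n+1$ gives

$$V_{n+1}\Big(\bigcup_lH_l\Big)\ge\tfrac12a2^{n/2}+\min_lV_{n+1+k}(H_l).$$

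Let $l$ attain this minimum, and add the inequalities $V_{n+i}(\bigcup H_{l'})\ge V_{n+i}(H_l)$ for $2\le i\le k$. This shows that $F_n=V_{n+1}+\dots+V_{n+k}$ satisfies (9). Hence $\Gamma\le Cr(kV_0(S)+\Delta)$.

Finally, descending to a subtree gives $V_0(S)\le V_n(S)+\Delta\sum_{m<n}2^{m/2}$. □

We now fix the parameters. Given $\delta$, take $\alpha$ from Lemma 6, and set $\alpha_1=\alpha\sqrt{\log2}$. Choose $r\ge200/\alpha$, and then $k$ such that $15r\,2^{(3-k)/2}\le\alpha_1$. Let $u_0\ge5$ be a sufficiently large absolute constant.

**Proposition 1.** *Consider an $n$-tree with root $x$, value $V$ and diameter $D$. Let $u_0\le u\le2^{n-k+2}$ and $\rho>0$, and set $R_y=\sqrt{L_y(\tau_x(\rho^2))}$ for $y$ in the tree. Each of the following holds with probability at least $1-e^{-u}$.*

(P1) *If $\rho\ge20D\sqrt u$, then $\max R_y\ge\rho+\alpha_1V$.*

(P2) *If $P\ge\max\{\rho,20D\sqrt u\}$, then $\min R_y\le\max\{\rho-\alpha_1V,\ 2\delta P\}$.*

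(P3) *Assume that $\delta=1/4$ and that $p$ has no $(j,\varepsilon)$-cycle. If $20D\sqrt u\le\rho\le V/K$, then $\min R_y=0$. Here $K$ depends only on $j$ and $\varepsilon$.*

**Proof.** We argue by induction on the tree. For a single state, (P1) and (P2) are trivial and (P3) is vacuous. Otherwise, let $m$ and $b$ be as in Definition 3.

*The induction step.* We shall use $N\le N_m$ of the subtrees, including the first. Set $w=\alpha b\sqrt{\log N}$, and let $D'\le\min\{D,5rb\}$ be the diameter of the set of their roots. We need

$$w\ge3D'\sqrt{2u}.\tag{10}$$

For $N=N_m$ we have $w=\alpha_1b2^{m/2}$, and (10) holds by the choice of $k$.

Under (10), apply Lemma 6 to the roots, with $2u$ in place of $u$. Apply the induction hypothesis to each of the $N$ subtrees, with $u'=4\log_2N$ and a deterministic level $\rho'$. This is allowed, because $u'\le2^{m+2}$ and, by (10), $\log N\ge18u$. The total probability of failure is at most

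$$Ce^{-2u}+Ne^{-u'}\le e^{-u}.$$

By the choice of $r$, the diameter $D''$ of each subtree satisfies

$$20D''\sqrt{u'}\le w.\tag{11}$$

Finally, let $y$ be the root of a subtree. If $R_y>\rho'$, then $\tau_y(\rho'^2)\le\tau_x(\rho^2)$. If $R_y\le\rho'$, the reverse inequality holds. Since local times are nondecreasing, the conclusion for that subtree passes to the whole tree.

*Proof of* (P1). Take $N=N_m$ and $\rho'=\rho+w$. Lemma 6(i) provides a root with $R_y>\rho'$, and (11) gives the hypothesis for its subtree.

*Proof of* (P2). Take $N=N_m$. Lemma 6(ii) provides a root with $R_y\le\max\{\rho-w,2\delta P\}$. If $\rho-w\le2\delta P$, we are done. Otherwise take $\rho'=\rho-w$. Then $w\le P$, so that (11) gives the hypothesis for the subtrees, with the same $P$.

*Proof of* (P3). Let $K'$ be given by Lemma 7, and set $K=\max\{5K',1/\alpha_1\}$. If $b\sqrt{\log N_m}\ge K'\rho$, Lemma 7 applied to the roots concludes the proof.

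Otherwise, let $N\le N_m$ be the largest integer for which $w\le\rho/2$. Since $b\le D\le\rho/20$, we have $N\ge2$. If $N<N_m$, then $w\ge\rho/4\ge5D\sqrt u$, so that (10) holds again. In either case, $b2^{m/2}\le Kw$.

Take $\rho'=\rho-w\ge\rho/2$. Lemma 6(ii) provides a root with $R_y\le\rho'$. Its subtree has value at least $V-Kw\ge K\rho'$, and (11) gives the remaining hypothesis because $w\le\rho'$. □

**Proposition 2.** *There is an absolute constant $C_0\ge1$ with the following property. Let $\delta\in(0,1)$, $u\ge1$ and $\rho\ge C_0\Delta\sqrt u$. Let $\sigma$ be either the constant $\rho^2$, or $\tau_x(\rho^2)$ for some $x\in S$. With probability at least $1-e^{-u}$,*

$$\max_y\sqrt{L_y(\sigma)}\ge\rho+c\Gamma-C\Delta\sqrt u,$$

$$\min_y\sqrt{L_y(\sigma)}\le\max\{\delta\rho,\ \rho-c_\delta\Gamma+C_\delta\Delta\sqrt u\}.$$

**Proof.** Set $u'=\max\{u+3,u_0\}$ and $\rho_\pm=\rho\pm4\Delta\sqrt{u'}$. Use the parameters attached to $1/4$ for the first inequality, and those attached to $\delta/4$ for the second. Let $n$ be the smallest integer with $2^{n-k+2}\ge u'$. Take the $n$-tree of Lemma 8, and let $x'$ be its root.

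Apply Lemma 5 at $x'$, with the weights $\mu$ if $\sigma=\rho^2$, and with the point mass at $x$ otherwise. Outside an event of probability $8e^{-u'}$,

$$\tau_{x'}(\rho_-^2)\le\sigma\le\tau_{x'}(\rho_+^2).$$

Now apply (P1) at level $\rho_-$, or (P2) at level $\rho_+$ with $P=\rho_+\le2\rho$. The total probability of failure is at most $18e^{-u'}\le e^{-u}$. □

### 3.5. Proofs of Theorems 2–4.

**Proof of Theorem 2.** We start with (B2), where the upper bound is (A1). If $t\ge C_1\Gamma^2$, with $C_1$ a large absolute constant, the lower bound follows from (A2). If $C\Delta^2\le t<C_1\Gamma^2$ and $C$ is large, then $\Delta/\Gamma$ is small. Proposition 2 with $u=1$ then gives $\max_y\sqrt{L_y(t)}\ge\sqrt t+c\Gamma$ with probability at least $1/2$. Since $\max_yL_y(t)\ge t$ always, (B2) follows.

For the upper bound in (B1), let $\eta=(1-\delta)/2$ and $t_*=C\Gamma^2/\eta^2$. Set

$$U_i=\|L(it_*)-L((i-1)t_*)-t_*\|.$$

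By (A1), the conditional mean of $U_i$ given the past is at most $\eta t_*/2$. Let $J$ be the first $j\ge1$ with $\sum_{i\le j}(U_i-\eta t_*)\le0$. The stopped sums are at least $-\eta t_*$, so optional stopping gives $\mathbf EJ\le2$. At time $t=Jt_*$ we have $\|L(t)-t\|\le\eta t$, and hence $B_\delta\le B^*_\delta\le Jt_*$.

For the lower bound, let $(x,y)$ maximize $h$, and start at $x$. The Markov property gives $\mathbf E_xT_y^2\le2h(x,y)^2$. Since $h(x,y)\ge\Delta^2/2$, the Paley–Zygmund inequality shows that $B_\delta\ge T_y>\Delta^2/4$ with probability at least $1/8$.

Set $t_{-1}=\Delta^2/4$, and $t_i=C_0^2\Delta^2\,2^{i+2}$ for $i\ge0$. Choose $\delta'$ with $\delta'^2<\delta/(16C_0^2)$. Apply Proposition 2 with $\delta'$, $\rho^2=t_i$ and $u=2^{i+2}$. For a suitable $c_\delta$, outside an event of probability $1/50$,

$$\min_zL_z(t_i)\le\delta'^2t_i<\delta t_{i-1}\qquad\text{for all }i\ge0\text{ with }t_i\le c_\delta\Gamma^2.$$

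This excludes $B_\delta\in[t_{i-1},t_i)$ for those $i$. The ratios $t_i/t_{i-1}$ are at most $16C_0^2$. Hence $B_\delta\ge c_\delta\Gamma^2/(16C_0^2)$ with probability at least $1/10$. □

**Proof of Theorem 3.** Only the lower bound in (C1) needs proof. Take $\delta=1/4$ and $u=u_0$. Lemma 8 provides a tree to which Proposition 1 applies, with root $x$ and value $V\ge c\Gamma-C\Delta$.

If $\Gamma\le C_{j,\varepsilon}\Delta$, the bound $t_{\rm cov}\ge\Delta^2/2$ suffices. Otherwise $\rho=V/K$ is at least $c_{j,\varepsilon}\Gamma$ and at least $20\Delta\sqrt{u_0}$. By (P3) and Lemma 5, with probability at least $1/2$ some state is unvisited at time $\tau_x(\rho^2)$, and $\tau_x(\rho^2)\ge\rho^2/2$. This proves (C1).

In (C2), any $j$ consecutive steps follow the cycle with probability at least $9/10$. Hence $t_{\rm cov}\le2j$, and all commute times are at least $9j/10$. A space of $j$ points at mutual distances at least $b$ has $\gamma_2\ge cb\sqrt{\log j}$, and (C2) follows. □

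**Proof of Theorem 4.** Let $A\subseteq\mathcal K$ be finite. The time change by $\sum_{y\in A}L_y$ turns the process into an irreducible Markov chain on $A$, with occupation times $L_y$ [Sharpe (1988), Section 65]. By our normalization, the counting measure is invariant.

In the conventions of Section 2, the local times and commute times of this chain are the same multiple of $L_y$ and of $\kappa$. Lemma 1 therefore shows that $G$ exists. Proposition 2 with $\sigma=\tau_x(\rho^2)$ is homogeneous, so it applies to $L$ and $\kappa$ on $A$.

Fix $\rho>0$ and $u\ge1$. Let $\Delta_\eta$ be the $\sqrt\kappa$-diameter of the ball of radius $\eta$ around $x$. It tends to $0$ with $\eta$, so that $\rho\ge C_0\Delta_\eta\sqrt u$ for small $\eta$. Let $A$ consist of $x$ and finitely many points of $\mathcal D$ in this ball. By Proposition 2 and the majorizing measure theorem, with probability at least $1-e^{-u}$,

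$$\max_{y\in A}\sqrt{L_y(\tau_x(\rho^2))}\ge\rho+c\,\mathbf E\max_{y\in A}(G_y-G_x)-C\Delta_\eta\sqrt u.$$

Let $A$ increase to all such points, then let $\eta\to0$, and then $u\to\infty$. Almost surely, for all rational $\rho>0$,

$$\limsup_{y\to x,\ y\in\mathcal D}\sqrt{L_y(\tau_x(\rho^2))}\ge\rho+c\beta(x).$$

If $L_x(t)>\rho^2$, then $t\ge\tau_x(\rho^2)$. Letting $\rho$ increase to $\sqrt{L_x(t)}$ proves the first assertion.

Since $L_x(t)>0$ for large $t$, boundedness of the local times forces $\beta<\infty$ on $\mathcal K$. A finite cover by balls then shows that $G$ is bounded on $\mathcal D$, so that it has a bounded version.

Similarly, continuity of the local times forces $\beta=0$ on $\mathcal K$. Given $\varepsilon>0$, cover $\mathcal K$ by finitely many open balls such that, on each, the oscillation of $G$ over $\mathcal D$ has mean at most $\varepsilon$. For small $\eta$, any two points within distance $\eta$ lie in a common ball.

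In each ball, the supremum of $|G_y-G_z|$ over such pairs in $\mathcal D$ has mean at most $\varepsilon$. By Gaussian concentration and the continuity of $\kappa$, its fluctuations vanish as $\eta\to0$. The mean modulus of continuity of $G$ on $\mathcal D$ therefore has limit at most $\varepsilon$. As $\varepsilon$ is arbitrary, $G$ is almost surely uniformly continuous on $\mathcal D$, and it extends to a continuous version on $\mathcal K$. □

## REFERENCES

- ALDOUS, D. J. and FILL, J. A. (2002). *Reversible Markov Chains and Random Walks on Graphs.* Unfinished monograph.
- ASADI, A. R. and ABBE, E. (2020). Chaining meets chain rule: multilevel entropic regularization and training of neural networks. *J. Mach. Learn. Res.* **21**.
- BARLOW, M. T. (1988). Necessary and sufficient conditions for the continuity of local time of Lévy processes. *Ann. Probab.* **16** 1389–1427.
- CHATTERJEE, S. (2005). A simple invariance theorem. Preprint.
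- CHERNOZHUKOV, V., CHETVERIKOV, D. and KATO, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* **41** 2786–2819.
- DING, J., LEE, J. R. and PERES, Y. (2012). Cover times, blanket times, and majorizing measures. *Ann. of Math.* **175** 1409–1471.
- DOYLE, P. G. and STEINER, J. (2011). Commuting time geometry of ergodic Markov chains. Preprint.
- EISENBAUM, N. and KASPI, H. (2007). On the continuity of local times of Borel right Markov processes. *Ann. Probab.* **35** 915–934.
- ETHIER, S. N. and KURTZ, T. G. (1986). *Markov Processes: Characterization and Convergence.* Wiley, New York.
- FOSTER, R. M. (1949). The average impedance of an electrical network. In *Reissner Anniversary Volume* 333–340. Edwards, Ann Arbor.
- GAUDILLIÈRE, A. and LANDIM, C. (2014). A Dirichlet principle for non reversible Markov chains and some recurrence theorems. *Probab. Theory Related Fields* **158** 55–89.
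- KAHN, J., KIM, J. H., LOVÁSZ, L. and VU, V. H. (2000). The cover time, the blanket time, and the Matthews bound. In *Proc. 41st Annual Symposium on Foundations of Computer Science* 467–475.
- MARCUS, M. B. and ROSEN, J. (1992). Sample path properties of the local times of strongly symmetric Markov processes via Gaussian processes. *Ann. Probab.* **20** 1603–1684.
- MARCUS, M. B. and ROSEN, J. (2017). Conditions for permanental processes to be unbounded. *Ann. Probab.* **45** 2059–2086.
- MATTHEWS, P. (1988). Covering problems for Markov chains. *Ann. Probab.* **16** 1215–1228.
- ROSENBERG, D., SOLAN, E. and VIEILLE, N. (2004). Approximating a sequence of observations by a simple process. *Ann. Statist.* **32** 2742–2775.
- SHARPE, M. (1988). *General Theory of Markov Processes.* Academic Press, Boston.
- TALAGRAND, M. (2014). *Upper and Lower Bounds for Stochastic Processes.* Springer, Heidelberg.
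- WINKLER, P. and ZUCKERMAN, D. (1996). Multiple cover time. *Random Structures Algorithms* **9** 403–411.
- ZHAI, A. (2018). Exponential concentration of cover times. *Electron. J. Probab.* **23**.
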